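\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Res}{\mathop{\rm Res}}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\Br}{\mathop{\rm Br}\nolimits}
\newcommand{\TV}{\mathop{\rm TV}\nolimits}
\newcommand{\Hom}{\mathop{\rm Hom}\nolimits}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\textbf{Modular functors, pseudo-Anosov mapping classes,\\ and the Andersen--Masbaum--Ueno conjecture}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract}\end{center}

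We show that a mapping class of a surface of negative Euler characteristic has a pseudo-Anosov piece if and only if it has infinite order in some modular functor. Explicit unitary modular functors, built from the $SO(3)$ theory and a symmetric group, suffice. The main step concerns the $SO(3)$ theory itself. On a surface with boundary, we prove the Andersen--Masbaum--Ueno conjecture at all prime levels above an explicit bound, for every mapping class whose action on homology has an eigenvalue outside the unit circle. On a closed surface, we prove it for these mapping classes at all large primes outside an explicit Chebotarev set, which is empty when there is a multiple eigenvalue. The proofs rest on a Verlinde-type formula for the Brauer character of the quantum representation modulo $p$.

\tableofcontents

\section{Introduction}

\subsection*{Background}

A modular functor assigns projective representations of the mapping class group to every compact oriented surface with labeled boundary. In all of them, Dehn twists have finite order. This is Vafa's theorem \cite{Vafa}. Andersen, Borot and Orantin \cite{ABO} obtain it for arbitrary modular functors from the Chern classes of bundles over the moduli space of curves, and note that it extends to products of twists along disjoint curves. By the Nielsen--Thurston classification, a mapping class either has a power which is such a product, or has a pseudo-Anosov piece. Only the second kind can have infinite order, and one would like to know whether it always does.

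Andersen, Masbaum and Ueno \cite{AMU} conjectured that this already happens in the Witten--Reshetikhin--Turaev theories. We use the formulation of \cite{DK1}.

\medskip
\noindent\textbf{AMU conjecture.} \emph{Let $\Sigma$ be a compact oriented surface with $\chi(\Sigma)<0$, and $\varphi$ a mapping class with a pseudo-Anosov piece. At every sufficiently large level, there is a labeling of $\partial\Sigma$ for which $\varphi$ has infinite order in the $SO(3)$ quantum representation.}
\medskip

The closed torus must be excluded, since its quantum representations have finite projective image \cite{NS}. The quantum representations are asymptotically faithful \cite{A06,FWW}, and they determine the Nielsen--Thurston type through curve operators \cite{A08}. These results do not say whether a given element has infinite order at a given level.

The conjecture is known for the four-holed sphere \cite{AMU} and the one-holed torus \cite{Sa}, and for classes on holed spheres that are detected by the homology of a double cover \cite{EJ}. In these cases a homological representation appears as a limit of quantum representations of fixed dimension. In higher genus the dimensions grow with the level, and the known cases are special families. They include point-pushing maps \cite{KS,MS}, and monodromies of links whose Turaev--Viro invariants grow exponentially \cite{DK1,DK2}. Detcherry \cite{De} recently treated the derived subgroup of the Johnson kernel at prime levels, by means of the $h$-adic expansion. To our knowledge, no criterion was known which applies to a typical mapping class of genus $g\geq 3$, and it was not known whether every pseudo-Anosov class has infinite order in at least one modular functor.

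\subsection*{Contribution of the article}

Let $\Lambda_\varphi$ be the spectral radius of $\varphi$ acting on first homology. If $\Sigma$ has genus $g$ and non-empty boundary, and $\Lambda_\varphi>1$, we prove that the conclusion of the AMU conjecture holds at every prime level $p>\max(8g,(4\Lambda_\varphi)^g)$ (Theorem~\ref{boundary}). This is our first main result. For these surfaces, it reduces the conjecture at prime levels to mapping classes which are unipotent on homology.

On a closed surface there is no label to vary, and the argument is more delicate. Assume $\Lambda_\varphi>1$, and pass to a power whose homological eigenvalues generate a torsion-free group. We show that $\varphi$ has infinite order at all large primes $p$, except possibly when the eigenvalues are simple and the Frobenius at $p$ fixes all of them or inverts all of them (Theorem~\ref{closed}). For a random mapping class, the excluded primes have density at most $2/(2^g g!)$.

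We then combine this with Liu's theorem on the homology of finite covers \cite{Liu}. Every mapping class with a pseudo-Anosov piece has a power which lifts to a finite cover where it has infinite order at all large prime levels (Theorem~\ref{virtual}). All covers of degree $n$ are seen at once by a unitary modular functor $\mathcal V^{p,n}$, which couples $n$ copies of the $SO(3)$ theory to the finite gauge group $\mathfrak S_n$. We deduce our second main result, the converse of Vafa's theorem: \emph{a mapping class has a pseudo-Anosov piece if and only if it has infinite order in $\mathcal V^{p,n}$ for all large $n$ and all large primes $p$} (Theorem~\ref{main}). This requires no assumption on the action on homology.

The method is arithmetic. A matrix of finite order over $\Z[e^{2{\rm i}\pi/p}]$ has a \emph{rational} Brauer character at $p$. For quantum representations, Gilmer and Masbaum \cite{GM14,GM17} determined the reduction modulo $p$ in terms of the symplectic group. We sum their character in closed form (Proposition~\ref{formula}), and show that its values cannot be rational. Section~\ref{discussion} lists the cases of the AMU conjecture that remain open.

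\section{Quantum representations modulo $p$}

\subsection{Conventions}

Surfaces are compact, connected and oriented. The mapping class group $\Gamma(\Sigma)$ fixes the boundary pointwise. For $\varphi\in\Gamma(\Sigma)$, we denote by $\varphi_*\in Sp(2g,\Z)$ its action on the homology of the closed surface obtained by capping the boundary. Its characteristic polynomial is $P_\varphi$, and its spectral radius is $\Lambda_\varphi$.

Modular functors are taken in the sense of Walker, as in \cite{ABO}. A central extension of $\Gamma(\Sigma)$ acts on each space $\mathcal V_{\vec\lambda}(\Sigma)$. The central generator and the Dehn twists act with finite order, so all determinants are roots of unity. Hence a lift of $\varphi$ has finite order in $GL(\mathcal V_{\vec\lambda}(\Sigma))$ if and only if it has finite order in $PGL(\mathcal V_{\vec\lambda}(\Sigma))$. This property does not depend on the lift, and it is unchanged when $\varphi$ is replaced by a non-zero power.

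\subsection{The $SO(3)$ modular functor}

Let $p\geq5$ be a prime, $d=(p-1)/2$, and $\zeta$ a primitive $p$-th root of unity. The $SO(3)$ theory at level $p$ \cite{BHMV} has labels $2c$ with $0\leq c\leq d-1$. It comes from a modular category $\mathcal C_p$, which is unitary for a suitable choice of $\zeta$. We denote by $\rho_{p,c}$ the representation in which one boundary component has label $2c$ and the others have label $0$. For a closed surface we write $\rho_p=\rho_{p,0}$.

By \cite{GM07,GM14}, $\rho_{p,c}$ is realized on a free $\Z[\zeta]$-module, with a projective ambiguity given by powers of $\zeta$. We therefore regard $\rho_{p,c}(\varphi)$ as an invertible matrix over $\Z[\zeta]$, defined up to such a power.

The $SU(2)$ theory at level $p-2$ is the tensor product of a Galois conjugate of this theory with an abelian one \cite{BHMV}. So the results of Sections~\ref{Sboundary} and~\ref{Sclosed} also hold for it.

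\subsection{Brauer characters}

Fix a prime $\mathfrak P$ above $p$ in the ring of all algebraic integers. Its residue field is $\overline{\F}_p$, and $\zeta\equiv1$ modulo $\mathfrak P$. Every element of $\overline{\F}_p^{\times}$ is the reduction of a unique root of unity of order prime to $p$, which we call its \emph{lift}. If $B$ is an invertible matrix over $\Z[\zeta]$, we denote by $\Br(B)$ the sum of the lifts of the eigenvalues of $B$ modulo $\mathfrak P$, counted with multiplicity.

\begin{lemma}\label{rational}
If $B$ has finite order, then $\Br(B)\in\Q$.
\end{lemma}

\pf Write the order as $p^aN$ with $N$ prime to $p$. Choose $k\equiv0$ modulo $p^a$ and $k\equiv1$ modulo $N$. Roots of unity of $p$-power order reduce to $1$, so the eigenvalues of $B^k$ are the lifts of the reduced eigenvalues of $B$. Therefore
$$\Br(B)=\Tr B^k\in\Q(\zeta)\cap\Q(e^{2{\rm i}\pi/N})=\Q .$$
\epf

Let $N(a_1,\ldots,a_g,c)$ be the dimension of the space attached to a sphere with labels $2a_1,\ldots,2a_g,2c$. Define the Laurent polynomial
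\begin{equation}\label{chi}
\chi_{p,c}(t_1,\ldots,t_g)=\sum_{a_1,\ldots,a_g=0}^{d-1}N(a_1,\ldots,a_g,c)\prod_{i=1}^g\frac{t_i^{d-a_i}-t_i^{a_i-d}}{t_i-t_i^{-1}} .
\end{equation}

\begin{theorem}[Gilmer--Masbaum \cite{GM11,GM14,GM17}]\label{GM}
The composition factors of $\rho_{p,c}$ modulo $\mathfrak P$ factor through $Sp(2g,\F_p)$. They are restrictions of rational representations of $Sp(2g,\overline{\F}_p)$ whose formal characters add up to $\chi_{p,c}$. In particular, if $t_1^{\pm1},\ldots,t_g^{\pm1}$ are the lifts of the eigenvalues of $\varphi_*$ modulo $p$, then
\begin{equation}\label{BrGM}
\Br(\rho_{p,c}(\varphi))=\chi_{p,c}(t_1,\ldots,t_g).
\end{equation}
\end{theorem}

In \cite{GM17} the character is written as a sum over colorings of a lollipop tree. A coloring with stick colors $2a_i$ and loop colors $a_i+b_i$, where $0\leq b_i\leq d-1-a_i$, has weight $(d-1-a_i-2b_i)_{i=1}^g$. Summing over the $b_i$ and the trunk colors gives \eqref{chi}. We only use the identity \eqref{BrGM}.\footnote{The emphasis of \cite{GM17} is on $g\geq3$. For $g=1$, the reduction is the symmetric power ${\rm Sym}^{d-1-c}$ of the standard representation of $SL(2,\F_p)$ \cite{GM11}. For $g=2$, \eqref{BrGM} also follows by cutting a one-holed torus off the closed surface of genus $3$, because the Brauer characters of these symmetric powers are linearly independent.}

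\subsection{A Verlinde formula for the character}

In the rest of this section and in the next one, $t_1^{\pm1},\ldots,t_g^{\pm1}$ are as in Theorem~\ref{GM}. The symbol $\sum_y'$ denotes a sum over the $p$-th roots of unity $y\neq1$. Set
\begin{equation}\label{sc}
\Delta_t(y)=\prod_{i=1}^g(t_i+t_i^{-1}-y-y^{-1}),\qquad s_c=\frac1p{\sum_y}'\ \frac{y^c(1-y)}{\Delta_t(y)} .
\end{equation}
The denominators do not vanish, since the $t_i$ have order prime to $p$.

\begin{proposition}\label{formula}
Let $e$ be the number of indices $i$ with $t_i=1$. Then
$$\Br(\rho_{p,c}(\varphi))=\pm\,p^{e}s_c .$$
In particular, if $\rho_{p,c}(\varphi)$ has finite order, then $s_c\in\Q$.
\end{proposition}

\pf Write $[2a+1]_y=y^{-a}+y^{1-a}+\cdots+y^a$, and $[-1]_y=-1$. The Verlinde formula in genus $0$ reads
$$N(a_1,\ldots,a_g,c)=\frac1{2p}{\sum_y}'\,(2-y-y^{-1})\,[2c+1]_y\prod_{i=1}^g[2a_i+1]_y .$$
Put $u_a=[2a+1]_y$ and $v_a=(t^{d-a}-t^{a-d})/(t-t^{-1})$. These sequences satisfy
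$$u_{a+1}+u_{a-1}=(y+y^{-1})u_a,\qquad v_{a+1}+v_{a-1}=(t+t^{-1})v_a,\qquad u_d=v_d=0 .$$
With $W_a=u_av_{a+1}-u_{a+1}v_a$, we get the telescoping sum
$$(t+t^{-1}-y-y^{-1})\sum_{a=0}^{d-1}u_av_a=W_{d-1}-W_{-1}=v_0+v_{-1}=[p]_t .$$
Moreover $(2-y-y^{-1})[2c+1]_y=y^c(1-y)+y^{-c}(1-y^{-1})$. Inserting these identities in \eqref{chi} and using the symmetry $y\mapsto y^{-1}$, we find
$$\chi_{p,c}(t_1,\ldots,t_g)=s_c\prod_{i=1}^g[p]_{t_i}.$$
We have $[p]_1=p$, and for $t\neq1$,
$$[p]_t^2=\frac{(t^p-1)(t^{-p}-1)}{(t-1)(t^{-1}-1)} .$$
As $P_\varphi$ has integer coefficients, the map $t\mapsto t^p$ permutes the multiset of those $t_i^{\pm1}$ which differ from $1$. The product of the corresponding squares is therefore $1$, and $\prod_i[p]_{t_i}=\pm p^e$. The last claim follows from Lemma~\ref{rational}. \epf

\section{Surfaces with boundary}\label{Sboundary}

As a function of the label, $s_c$ satisfies a linear recurrence. We show that its minimal polynomial is the lifted characteristic polynomial.

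\begin{theorem}\label{boundary}
Let $\Sigma$ have genus $g\geq1$ and non-empty boundary, let $\varphi\in\Gamma(\Sigma)$, and let $p>8g$ be a prime.
\begin{itemize}
\item[$(i)$] If $\rho_{p,c}(\varphi)$ has finite order for $4g$ consecutive values of $c$, then $P_\varphi$ is congruent modulo $p$ to a product of cyclotomic polynomials of total degree $2g$.
\item[$(ii)$] Assume $\Lambda_\varphi>1$ and $p>(4\Lambda_\varphi)^g$. Then, among any $4g$ consecutive values of $c$, there is one for which $\rho_{p,c}(\varphi)$ has infinite order.
\end{itemize}
\end{theorem}

The condition $p>8g$ ensures that there are at least $4g$ labels.

\medskip
\pf $(i)$ -- Let $\tilde P(y)=\prod_i(y-t_i)(y-t_i^{-1})=(-y)^g\Delta_t(y)$, and consider
$$G(y)=\frac{1-y}{y\,(y^p-1)\,\Delta_t(y)} .$$
For $0\leq c\leq p-1$, the form $y^cG(y)\,\dd y$ is regular at $0$ and at $\infty$. Its residues at the $p$-th roots of unity other than $1$ add up to $s_c$. Its remaining poles are the roots $\alpha$ of $\tilde P$. The function $(1-y)/(y^p-1)$ is regular and non-zero at each such $\alpha$, including $\alpha=1$. So the order of the pole at $\alpha$ is exactly the multiplicity $m_\alpha$ of $\alpha$ in $\tilde P$. By the residue theorem,
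$$s_c=\sum_\alpha Q_\alpha(c)\,\alpha^c\qquad(0\leq c\leq p-1),$$
where $Q_\alpha$ is a polynomial of degree exactly $m_\alpha-1$.

The right-hand side is a linear recurrence sequence with minimal polynomial $\tilde P$. Its first $2g$ shifts are linearly independent, and each of them is determined by any $2g$ consecutive values. Thus the Hankel matrix $(s_{c_0+i+j})_{0\leq i,j<2g}$ is invertible, where $c_0$ is the first of our $4g$ labels. Writing $\tilde P(y)=y^{2g}+\sum_{j<2g}\pi_jy^j$, the $\pi_j$ form the unique solution of
$$\sum_{j=0}^{2g-1}s_{c_0+i+j}\,\pi_j=-s_{c_0+i+2g},\qquad 0\leq i<2g .$$
By Proposition~\ref{formula}, this system has rational coefficients. So $\tilde P\in\Q[y]$. Its roots are roots of unity, hence it is a product of cyclotomic polynomials. By construction it is congruent to $P_\varphi$ modulo $p$.

$(ii)$ -- Suppose the contrary. The coefficients of $\tilde P$ are bounded in absolute value by $\binom{2g}{g}\leq4^g/2$. Those of $P_\varphi$ are bounded by $\binom{2g}{g}\Lambda_\varphi^g$, since at most $g$ eigenvalues lie outside the unit circle. The coefficients of $P_\varphi-\tilde P$ are then multiples of $p$ of absolute value less than $p$. So $P_\varphi=\tilde P$, which contradicts $\Lambda_\varphi>1$. \epf

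\section{Closed surfaces}\label{Sclosed}

\subsection{Statement}

We call $\varphi$ \emph{neat} if the eigenvalues of $\varphi_*$ generate a torsion-free group $A\subset\overline\Q{}^\times$. Every mapping class has a neat power. We denote by $E\subset A$ the set of eigenvalues and by $K$ the number field they generate. The group ${\rm Gal}(K/\Q)$ acts on $A$ and on $E$.

\begin{theorem}\label{closed}
Let $\Sigma$ be closed of genus $g\geq2$, and let $\varphi\in\Gamma(\Sigma)$ be neat with $\Lambda_\varphi>1$.
\begin{itemize}
\item[$(i)$] If $\varphi_*$ has a multiple eigenvalue, then $\rho_p(\varphi)$ has infinite order for all but finitely many primes $p$.
\item[$(ii)$] If the eigenvalues are simple, the same holds for all but finitely many of the primes whose Frobenius element acts on $E$ neither as the identity nor as the inversion $\alpha\mapsto\alpha^{-1}$.
\end{itemize}
\end{theorem}

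Only $s_0$ is now available. We first show that its rationality forces a certain rational function to vanish, and then decide when this function can vanish.

\subsection{From roots of unity to a rational function}

The group $A$ is free abelian of positive rank, so its group algebra $\Q[A]$ is a ring of Laurent polynomials. Let $\mathbb K$ be its field of fractions. In the sums and fractions below, elements of $A$ are monomials in $\Q[A]$, not complex numbers.

The elements of $A$ are algebraic units. Reducing modulo $\mathfrak P$ and lifting gives a homomorphism from $A$ to the roots of unity, and hence a ring homomorphism $\tau_p:\Q[A]\to\overline\Q$. If $p$ is unramified in $K$ and $\sigma$ is the Frobenius element at $\mathfrak P$, then
\begin{equation}\label{frob}
\tau_p(\sigma\alpha)=\tau_p(\alpha)^p\qquad(\alpha\in A).
\end{equation}

\begin{lemma}\label{mann}
Let $S\subset A$ be finite. For all large $p$, the map $\tau_p$ is injective on the $\Q$-span of $S$.
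\end{lemma}

\pf We use Mann's theorem \cite{Mann}. Suppose $\sum_{j=1}^kf_j\eta_j=0$, where the $f_j$ are non-zero rationals and the $\eta_j$ are roots of unity, and no proper non-empty subsum vanishes. Then $(\eta_i/\eta_j)^m=1$ for all $i,j$, where $m$ is the product of the primes up to $k$.

If $\tau_p$ is not injective on the span of $S$, we obtain $\alpha\neq\beta$ in $S$ with $\tau_p(\alpha/\beta)^m=1$, where $m=|S|!$. So $(\alpha/\beta)^m\equiv1$ modulo $\mathfrak P$. As $A$ is torsion-free, $(\alpha/\beta)^m\neq1$. This leaves finitely many possibilities for $p$. \epf

Let $\alpha_1^{\pm1},\ldots,\alpha_g^{\pm1}$ be the eigenvalues listed with multiplicity, and write $x_\alpha=\alpha+\alpha^{-1}$. Set
$$F(y)=\frac{2-y-y^{-1}}{\prod_{i=1}^g(x_{\alpha_i}-y-y^{-1})} .$$
For $\sigma\in{\rm Gal}(K/\Q)$ and an indeterminate $z$, define
\begin{equation}\label{R}
R^\sigma(z)=\sum_{\alpha\in E}R_\alpha(z),\qquad R_\alpha(z)=\Res_{u=0}\ F(\alpha e^u)\,\frac{\sigma(\alpha)e^{zu}+1}{\sigma(\alpha)e^{zu}-1}\,\dd u .
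\end{equation}
For $\alpha\neq1$, $R_\alpha$ lies in $\mathbb K[z]$, and the substitution $u\mapsto-u$ shows that $R_{\alpha^{-1}}=R_\alpha$. If $1\in E$, then $R_1$ lies in $z^{-1}\mathbb K[z]$.

\subsubsection*{Absolute values}

A homomorphism $\nu:A\to\mathbb R$ defines a non-archimedean absolute value on $\mathbb K$, trivial on $\Q$, by
$$\Big|\sum_\alpha f_\alpha\,\alpha\Big|=\max_{f_\alpha\neq0}e^{\nu(\alpha)} .$$
We write $\|\alpha\|=\max(|\alpha|,|\alpha|^{-1})$. We call $\alpha\in E$ \emph{large} if $|\alpha|>1$, and we denote by $\Pi$ the product of the large eigenvalues, with multiplicity. For a large eigenvalue $\alpha$ of multiplicity $m_\alpha$, put
$$T(\alpha)=|\alpha|\prod_{i=1}^g\max(|\alpha|,\|\alpha_i\|)^{-1}.$$
We use two estimates.
\begin{itemize}
\item[(a)] The coefficients of the power series $u^{m_\alpha}F(\alpha e^u)$ have absolute value at most $T(\alpha)$, with equality for the constant term. Indeed, take a factor $x_{\alpha_i}-\alpha e^u-\alpha^{-1}e^{-u}$, and divide it by $u$ if $\alpha_i=\alpha^{\pm1}$. Its constant term has absolute value $\max(|\alpha|,\|\alpha_i\|)$, and no other coefficient is larger. The numerator of $F$ behaves in the same way.
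\item[(b)] For $\beta\in A\setminus\{1\}$, the Taylor coefficients in $w$ of $(\beta e^w+1)/(\beta e^w-1)$ have absolute value at most $1$. If $\nu(\beta)\neq0$, the constant term is congruent to the sign of $\nu(\beta)$ modulo the maximal ideal, and all other coefficients have absolute value exactly $\|\beta\|^{-1}$.
\end{itemize}
In particular, the coefficients of $R_\alpha$ have absolute value at most $T(\alpha)$ when $\alpha$ is large.

\begin{proposition}\label{vanish}
If $\rho_p(\varphi)$ has finite order for infinitely many primes $p$ with Frobenius element $\sigma$, then $R^\sigma=0$.
\end{proposition}

\pf The denominators in \eqref{R} are products of finitely many fixed non-zero elements of $\Q[A]$, namely differences of elements of $E\cup\{1\}$ and monomials. By Lemma~\ref{mann}, $\tau_p$ does not kill them when $p$ is large. So $\tau_p$ preserves the multiplicities of the eigenvalues and can be applied to \eqref{R}.

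Let $F_t$ be the image of $F$ under $\tau_p$. By \eqref{sc}, $s_0=\frac1{2p}\sum_y'F_t(y)$. Consider the form
$$F_t(y)\,\frac{y^p+1}{y^p-1}\,\frac{\dd y}{y} .$$
It is regular at $0$ and $\infty$ because $g\geq2$, and it is regular at $1$ if $1\notin E$. Its residues at the $p$-th roots of unity other than $1$ add up to $4s_0$. By \eqref{frob}, its residue at $\tau_p(\alpha)$ is $\tau_p(R_\alpha(p))$. Therefore
$$\tau_p(R^\sigma(p))=-4s_0,$$
and this number is rational for our primes by Proposition~\ref{formula}.

Write $R^\sigma(z)=N(z)/D$ with $N(z)\in\Q[A][z^{\pm1}]$ and $D$ a product of the denominators above. The element $N(p)+4s_0D$ of $\Q[A]$ is killed by $\tau_p$, and its support lies in a finite set independent of $p$. By Lemma~\ref{mann} it is zero for large $p$. Thus $R^\sigma(p)\in\Q$ for infinitely many $p$. By interpolation, all coefficients of $R^\sigma(z)$ are rational.

Now choose $\nu$ injective. For a large $\alpha$ we have $T(\alpha)\leq|\alpha|^{1-g}<1$. If $1\in E$, the coefficients of $R_1$ are bounded by $|\Pi|^{-1}<1$. So every coefficient of $R^\sigma$ has absolute value less than $1$. Being rational, it is zero. \epf

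\subsection{Non-vanishing}

\begin{proposition}\label{nonvanish}
If $R^\sigma=0$, then all eigenvalues are simple, and $\sigma$ acts on $E$ as the identity or as the inversion.
\end{proposition}

\pf We exclude the other possibilities one at a time. Congruences are modulo the maximal ideal of the absolute value in use.

\medskip\noindent\emph{Step 1: $1$ is not an eigenvalue.} Suppose that it has multiplicity $2e>0$, and choose $\nu$ injective. Only $R_1$ contributes to the coefficient of $z^{-1}$ in $R^\sigma$. This coefficient is twice the coefficient of $u^0$ in $F(e^u)$. Coefficientwise,
$$\Pi\,F(e^u)\equiv(2-2\cosh u)^{1-e}=\big(2\sin(w/2)\big)^{2-2e},\qquad w={\rm i}u .$$
The constant term on the right is positive, since all even Taylor coefficients of $w/\sin w$ are positive. This contradicts $R^\sigma=0$.

\medskip
From now on $1\notin E$. We say that $\alpha\in E$ is \emph{moved} if $\sigma\alpha\neq\alpha^{\pm1}$. To a moved eigenvalue $\alpha$ we attach the following data. Let $\gamma$ be the primitive element of $A$ of which $\alpha$ is a positive power. Let $k$ be the total multiplicity of the eigenvalues which are positive powers of $\gamma$. The element $\sigma\gamma$ is primitive and differs from $\gamma^{\pm1}$. So we can choose $\nu$ with kernel exactly $\gamma^\Z$ and with $\nu(\sigma\gamma)>0$. The residue field of this absolute value is $\Q(\gamma)$. For every large eigenvalue $\beta$,
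\begin{equation}\label{wall}
|\Pi|\,T(\beta)\leq|\beta|^{1-k},
\end{equation}
with equality only if $|\beta|$ is minimal among the large eigenvalues.

\medskip\noindent\emph{Step 2: every moved eigenvalue has $k=1$.} Suppose $k\geq2$. By \eqref{wall}, $\Pi R_\beta\equiv0$ for all large $\beta$. Let $F_\gamma$ be obtained from $F$ by keeping in the denominator only the $k$ factors with $\alpha_i\in\gamma^\Z$. If $\beta$ is a positive power of $\gamma$, then $\nu(\sigma\beta)>0$, so the fraction in \eqref{R} is congruent to $1$ by (b). Hence
$$\Pi R^\sigma\equiv2\sum_{\beta\in E\cap\gamma^{\Z_{>0}}}\ \Res_{y=\beta}\ F_\gamma(y)\,\frac{\dd y}{y} .$$
Evaluate this rational function at a real number $\gamma>1$. There is no pole at infinity since $k\geq2$. So the sum of residues is minus the average of $F_\gamma$ over the unit circle. But $F_\gamma$ is positive on the unit circle away from $y=1$. Thus $R^\sigma\neq0$, a contradiction.

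\medskip\noindent\emph{Step 3: all eigenvalues are simple.} Let $m$ be the largest multiplicity and suppose $m\geq2$. By Step~2, no multiple eigenvalue is moved. Choose $\nu$ injective. Only the eigenvalues of multiplicity $m$ contribute to the coefficient of $z^{m-1}$ in $R^\sigma$. By (a) and (b), a large one contributes, together with its inverse, a term of absolute value exactly
$$\frac{T(\alpha)}{|\alpha|}=\prod_{i=1}^g\max(|\alpha|,\|\alpha_i\|)^{-1}.$$
On the set of large eigenvalues, this is a strictly decreasing function of $|\alpha|$. The terms have distinct absolute values, so their sum is not zero. This is a contradiction.

\medskip
Now that all poles are simple, \eqref{R} becomes
\begin{equation}\label{simple}
R_\alpha=w_\alpha\,\frac{v(\alpha)}{v(\sigma\alpha)},\qquad v(\alpha)=\frac{\alpha-1}{\alpha+1},\qquad w_\alpha=\prod_{i\,:\,\alpha_i\neq\alpha^{\pm1}}\frac1{x_{\alpha_i}-x_\alpha} .
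\end{equation}

\noindent\emph{Step 4: no eigenvalue is moved.} Suppose that $\alpha$ is moved, and use the absolute value attached to it. As $k=1$, the only eigenvalues in $\gamma^\Z$ are $\alpha^{\pm1}$. Let $J$ be the set of large eigenvalues of minimal absolute value. It is non-empty, since $\sigma\alpha$ is large. By \eqref{wall} and \eqref{simple},
\begin{equation}\label{red}
\tfrac12\,\Pi R^\sigma\equiv v(\alpha)-\sum_{\beta\in J}\kappa_\beta\prod_{\beta'\in J\setminus\{\beta\}}\frac1{1-\beta/\beta'} .
\end{equation}
Here $\kappa_\beta$ is the residue class of $1/v(\sigma\beta)$. It equals the sign of $\nu(\sigma\beta)$ if this number is non-zero, and $\pm1/v(\alpha)$ otherwise.

If $J$ has one element, \eqref{red} is visibly non-zero. Otherwise, the ratios of elements of $J$ are powers of $\gamma$. Let $\beta_-$ and $\beta_+$ be the elements with the smallest and the largest exponent. Since $\nu(\sigma\gamma)>0$, we have $\nu(\sigma\beta_-)<\nu(\sigma\beta_+)$. So at least one of the following holds.
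\begin{itemize}
\item $\nu(\sigma\beta_-)<0$. As $\gamma\to\infty$, we have $v(\alpha)\to1$, and only $\beta_-$ survives in the sum. Then \eqref{red} tends to $2$.
\item $\nu(\sigma\beta_+)>0$. As $\gamma\to0$, we have $v(\alpha)\to-1$, and only $\beta_+$ survives in the sum. Then \eqref{red} tends to $-2$.
\end{itemize}
In both cases $R^\sigma\neq0$, a contradiction.

\medskip\noindent\emph{Step 5: the signs agree.} We now have $\sigma\alpha_i=\alpha_i^{\epsilon_i}$ with $\epsilon_i=\pm1$. Choose $\nu$ injective, and arrange that $|\alpha_1|>\cdots>|\alpha_g|>1$. Lagrange interpolation gives $\sum_iw_{\alpha_i}=0$, because $g\geq2$. By \eqref{simple},
$$R^\sigma=2\sum_{i=1}^g\epsilon_iw_{\alpha_i}=-4\epsilon_g\sum_{i\,:\,\epsilon_i\neq\epsilon_g}w_{\alpha_i} .$$
We have $|w_{\alpha_{i+1}}/w_{\alpha_i}|=|\alpha_i/\alpha_{i+1}|^{g-i-1}$. So $w_{\alpha_1},\ldots,w_{\alpha_{g-1}}$ have distinct absolute values, and the last sum can only vanish if it is empty. \epf

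\noindent\textbf{Proof of Theorem~\ref{closed}.} If the theorem fails, there are infinitely many counterexamples $p$ with the same Frobenius element $\sigma$. Proposition~\ref{vanish} gives $R^\sigma=0$, and Proposition~\ref{nonvanish} gives a contradiction. \epf

Chebotarev's theorem now yields the following.

\begin{corollary}\label{density}
Under the hypotheses of Theorem~\ref{closed}, the primes for which $\rho_p(\varphi)$ has infinite order have lower density at least $1-2/[K:\Q]$. There are infinitely many of them, except possibly when the eigenvalues are simple and all lie in one real quadratic field.
\end{corollary}

\section{A converse to Vafa's theorem}

\subsection{Finite covers}

The following theorem was conjectured by McMullen. For surfaces with boundary it was also obtained by Hadari \cite{Ha}.

\begin{theorem}[Liu \cite{Liu}]\label{liu}
If $\varphi\in\Gamma(\Sigma)$ has a pseudo-Anosov piece, there is a connected finite cover of $\Sigma$ and a lift of a power of $\varphi$ whose action on the first homology of the cover has an eigenvalue outside the unit circle.
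\end{theorem}

\begin{theorem}\label{virtual}
Let $\Sigma$ be closed of genus at least $2$, and let $\varphi\in\Gamma(\Sigma)$ have a pseudo-Anosov piece. There is a connected finite cover $\tilde\Sigma\to\Sigma$ and a lift $\tilde\varphi$ of a power of $\varphi$ such that $\rho_p(\tilde\varphi)$ has infinite order for all large primes $p$.
\end{theorem}

\pf Let $\Sigma'$ and $\varphi'$ be given by Theorem~\ref{liu}. The group $\pi_1(\Sigma')$ maps onto a free group of rank $2$, hence onto $\mathfrak S_3$. Let $\tilde\Sigma\to\Sigma'$ be the corresponding regular cover. There are finitely many homomorphisms $\pi_1(\Sigma')\to\mathfrak S_3$, so a power of $\varphi'$ has a lift $\tilde\varphi$ which commutes with the deck group. Taking a further power, we may assume that $\tilde\varphi$ is neat.

By transfer, $\Lambda_{\tilde\varphi}>1$. The two-dimensional irreducible representation of $\mathfrak S_3$ occurs in $H_1(\tilde\Sigma,\mathbb C)$, with multiplicity $-2\chi(\Sigma')>0$. Every eigenvalue of $\tilde\varphi_*$ on this isotypic component is multiple. So Theorem~\ref{closed}$(i)$ applies. \epf

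\subsection{The modular functors $\mathcal V^{p,n}$}

Covers of degree $n$ are governed by permutation orbifolds, see for instance \cite{BS}. We only need a doubled version, which has an elementary description.

Take $\mathcal C_p$ unitary, and let $\mathfrak S_n$ act on $\mathcal C_p^{\boxtimes n}$ by permuting the factors. Let $\mathcal D=\mathcal C_p^{\boxtimes n}\rtimes\mathfrak S_n$ be the crossed product. Its simple objects are the pairs $(X,s)$, where $X=X_1\boxtimes\cdots\boxtimes X_n$ is simple and $s\in\mathfrak S_n$. The tensor product is
$$(X,s)\otimes(Y,s')=(X\otimes s(Y),ss').$$
This is a unitary fusion category, of global dimension $n!\,(\dim\mathcal C_p)^n$. Its Drinfeld center is a unitary modular category \cite{Mu}. We denote by $\mathcal V^{p,n}$ the associated modular functor \cite{Tu,AP}.

Let $M_\varphi$ be the mapping torus of a mapping class of a closed surface. The Turaev--Viro theory of $\mathcal D$ is the Reshetikhin--Turaev theory of its center \cite{TVi}. The Turaev--Viro invariant of a modular category is the squared modulus of its Reshetikhin--Turaev invariant \cite{Tu}. Hence
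\begin{equation}\label{traces}
\Tr\mathcal V^{p,n}(\varphi)=\TV_{\mathcal D}(M_\varphi),\qquad|\Tr\rho_p(\varphi)|^2=\TV_{\mathcal C_p}(M_\varphi).
\end{equation}

\begin{lemma}\label{wreath}
Let $M$ be a closed connected oriented $3$-manifold. For $f:\pi_1(M)\to\mathfrak S_n$, let $M_f$ be the corresponding $n$-sheeted cover, possibly disconnected. Then
$$\TV_{\mathcal D}(M)=\frac1{n!}\sum_{f\in\Hom(\pi_1(M),\mathfrak S_n)}\TV_{\mathcal C_p}(M_f).$$
\end{lemma}

\pf We use the state sum of \cite{BW}, on a triangulation with $v$ ordered vertices. It is $(\dim\mathcal D)^{-v}$ times a sum over labelings of the edges $ij$ by simple objects $(X_{ij},s_{ij})$. The space attached to a triangle $012$ vanishes unless $s_{02}=s_{01}s_{12}$. In that case it equals
$$\bigotimes_{a=1}^n\Hom_{\mathcal C_p}\big(X_{02,a},\ X_{01,a}\otimes X_{12,s_{01}^{-1}(a)}\big).$$
So only cocycles $s$ contribute. A cocycle defines a triangulated cover, in which the lift of the edge $ij$ starting on sheet $a$ ends on sheet $s_{ij}^{-1}(a)$. Give this lifted edge the label $X_{ij,a}$. The space above is then the tensor product of the spaces attached to the lifts of the triangle.

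Dimensions and associators in $\mathcal D$ are computed factor by factor. Hence the weight of each edge and of each tetrahedron is the product of the weights of its lifts. For a fixed cocycle with monodromy $f$, the sum over the $X_{ij}$ is therefore $(\dim\mathcal C_p)^{nv}\TV_{\mathcal C_p}(M_f)$. Each $f$ comes from exactly $(n!)^{v-1}$ cocycles, and the formula follows. \epf

\subsection{Detection of pseudo-Anosov pieces}

\begin{theorem}\label{main}
Let $\Sigma$ be a compact connected oriented surface with $\chi(\Sigma)<0$, and let $\varphi\in\Gamma(\Sigma)$. The following are equivalent.
\begin{itemize}
\item[$(i)$] $\varphi$ has a pseudo-Anosov piece.
\item[$(ii)$] There are a modular functor $\mathcal V$ and a labeling $\vec\lambda$ of $\partial\Sigma$ such that $\varphi$ has infinite order on $\mathcal V_{\vec\lambda}(\Sigma)$.
\item[$(iii)$] There are $n_0$ and $p_0$ such that, for all $n\geq n_0$ and all primes $p\geq p_0$, $\varphi$ has infinite order on $\mathcal V^{p,n}_{\vec\lambda}(\Sigma)$ for some labeling $\vec\lambda$.
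\end{itemize}
\end{theorem}

\pf Clearly $(iii)$ implies $(ii)$. If $(i)$ fails, a power of $\varphi$ is a product of Dehn twists along disjoint curves, and it has finite order in every modular functor \cite{Vafa,ABO}. So $(ii)$ implies $(i)$. It remains to deduce $(iii)$ from $(i)$.

We first reduce to closed surfaces. Glue a one-holed torus to each boundary component and extend $\varphi$ by the identity. The extension has a pseudo-Anosov piece. By factorization, it has finite order in a given modular functor as soon as $\varphi$ has finite order for all labelings. So we may assume that $\Sigma$ is closed.

Let $\tilde\Sigma$, $\tilde\varphi$ and $p_0$ be given by Theorem~\ref{virtual}. Let $n_0$ be the degree of the cover, and replace $\varphi$ by the power which $\tilde\varphi$ lifts. Fix a prime $p\geq p_0$ and an integer $n\geq n_0$.

The matrix $\rho_p(\tilde\varphi)$ has infinite order, and it is diagonalizable by unitarity. Its eigenvalues are algebraic integers, and they are not all roots of unity. By Kronecker's theorem, there is an automorphism $\sigma$ of $\overline\Q$ such that $B=\sigma(\rho_p(\tilde\varphi))$ has spectral radius $\theta>1$. The matrix $B'=\sigma(\rho_p(\varphi))$ has spectral radius at least $1$, since its determinant is a root of unity.

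For $j\geq1$, every component of a finite cover of $M_{\varphi^j}$ is a mapping torus. By \eqref{traces}, its invariant $\TV_{\mathcal C_p}$ has the form $b\bar b$ with $b\in\Z[\zeta]$. All Galois conjugates of such a number are non-negative. One of the $n$-sheeted covers is the disjoint union of $M_{\tilde\varphi^j}$ and $n-n_0$ copies of $M_{\varphi^j}$. Keeping only this term in Lemma~\ref{wreath}, we get
\begin{equation}\label{lower}
\sigma\big(\Tr\mathcal V^{p,n}(\varphi)^j\big)\ \geq\ \frac1{n!}\,|\Tr B^j|^2\,|\Tr B'^j|^{2(n-n_0)} .
\end{equation}
By Dirichlet's approximation theorem, there are arbitrarily large $j$ for which all eigenvalues of $B^j$ and $B'^j$ have argument in $[-\pi/3,\pi/3]$. For these $j$ we have $|\Tr B^j|\geq\theta^j/2$ and $|\Tr B'^j|\geq1/2$. So the right-hand side of \eqref{lower} is unbounded.

If $\mathcal V^{p,n}(\varphi)$ had finite order, the left-hand side would be a sum of $\dim\mathcal V^{p,n}(\Sigma)$ roots of unity, and would be bounded. Hence it has infinite order. \epf

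\section{Examples}

\subsection{The Fibonacci representation in genus $2$}

For $p=5$ and $g=2$, formula \eqref{chi} gives
$$\chi_{5,0}=1+(t_1+t_1^{-1})(t_2+t_2^{-1}).$$
Suppose that $P_\varphi$ is irreducible modulo $5$. Then $t_1=t$ has order $13$ or $26$, and we may take $t_2=t^5$. The Brauer character equals $1+t^4+t^{-4}+t^6+t^{-6}$. This is $1$ plus a Gaussian period of degree $3$, so it is irrational. By Lemma~\ref{rational}, $\rho_5(\varphi)$ has infinite order.

This applies to every mapping class with $P_\varphi=X^4-X^3-X^2-X+1$. The Galois group of this Salem polynomial is dihedral of order $8$. By the argument of the next paragraph, such a class has infinite order for a set of prime levels of lower density at least $3/4$.

\subsection{Random mapping classes}

Let $g\geq2$, and suppose that the Galois group of $P_\varphi$ is the full group of signed permutations, of order $2^gg!$. This group is not abelian, so $P_\varphi$ is not a product of cyclotomic polynomials, and $\Lambda_\varphi>1$. A neat power of $\varphi$ either has a multiple eigenvalue or has the same Galois group. We obtain the following.
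\begin{itemize}
\item If $\partial\Sigma\neq\emptyset$, the conclusion of the AMU conjecture holds for $\varphi$ at all large prime levels.
\item If $\Sigma$ is closed, it holds at a set of prime levels of lower density at least $1-2/(2^gg!)$.
\end{itemize}
For a random word in a finite symmetric generating set of $\Gamma(\Sigma)$, the hypothesis on the Galois group holds with probability tending to $1$ as the length grows \cite{JKZ}.

\section{Discussion and open questions}\label{discussion}

We have not proved the AMU conjecture in full. Three cases remain.

The first is that of composite levels. Our argument needs a prime at which the quantum parameter reduces to $1$, together with a description of the reduced representation.

The second is that of mapping classes with $\Lambda_\varphi=1$, such as the elements of the Torelli group. The Brauer character only depends on $\varphi_*$, so it gives no obstruction for them. Theorem~\ref{main} detects these classes, but it uses $\mathcal V^{p,n}$ in place of the $SO(3)$ theory. Within the $SO(3)$ theory, higher terms of the $h$-adic expansion are needed, as in \cite{De}.

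The third concerns closed surfaces at the primes left out of Theorem~\ref{closed}$(ii)$. Step~5 above shows that $R^\sigma$ does vanish there, so the Brauer character is zero for large $p$. At these primes, a proof of infinite order must use more than the semisimplification of $\rho_p$ modulo $\mathfrak P$.

\end{document}
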